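\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\wick}[1]{\,{:}#1{:}\,}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}

\title{Gaussian random waves from a dynamic Turing instability\\ in the isotropic Swift-Hohenberg equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the pattern that emerges from random initial data when the Swift-Hohenberg equation on $\R^2$ or $\R^3$ is driven slowly through its Turing bifurcation. A whole circle or sphere of wave vectors becomes unstable at once, so Ginzburg-Landau theory does not apply. We prove that its place is taken by an explicitly solvable Hartree equation. The solution grows, saturates nonlinearly, and then follows a branch of statistical states: Berry's Gaussian random wave, with half the mean square of a roll. If the parameter $v$ increases at rate $\eps$, this description holds from the critical window $v \sim \eps^{1/2}$ up to $v \sim \eps^{3/7}$. If $v$ is fixed, it holds up to time $v^{-4/3}$, which exceeds the Ginzburg-Landau time $v^{-1}$ by a power. Both ranges are up to logarithmic factors, and for Gaussian data we prove a matching lower bound for the error. The proof propagates a frequency-weighted Poincar\'e inequality for the law of the solution, using random matrix estimates for the linearized flow.
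\end{abstract}

\section{Introduction}
\label{sec:intro}

In one space dimension, small solutions near a Turing instability \cite{Turing} are described by a single modulated plane wave
\[
u(x,t) \approx \delta A(\delta x,\delta^2 t)\me^{ix} + c.c.,
\]
whose amplitude solves the Ginzburg-Landau (GL) equation. Two kinds of theorem support this description. Approximation theorems \cite{CE,KSM} show that it is accurate for times of order $\delta^{-2}$, and attractivity theorems \cite{Eckhaus} show that it applies to small initial data which have not been prepared in any way; see \cite{SU} for an account. Jelbart, Hummel and Kuehn \cite{JHK} carried the theory over to a slowly increasing parameter. For the Swift-Hohenberg (SH) equation on the line they derived non-autonomous GL equations, estimated the error, and proved that the loss of stability is delayed.

The systems for which the SH model was devised \cite{SH}, such as convection layers, extend in more than one direction and have no preferred direction. We therefore consider
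\begin{equation}
\label{eq:sh}
\partial_t u = -(1+\Delta)^2 u + vu - u^3, \qquad \partial_t v = \eps, \qquad x \in \R^d, \quad d \in \{2,3\},
\end{equation}
including the static case $\eps = 0$. All wave vectors with $|k| = 1$ now become unstable together. Existing approximation theorems single out finitely many of them, either through the initial data, as for the Newell-Whitehead equation \cite{NW,SchNW}, or through an anisotropy of the equation \cite{LS}. The formal fast-slow theory of \cite{JK} allows only one unbounded direction at a Turing bifurcation. The reduction in \cite{Melbourne} retains all directions, but leads again to an equation of SH type. Unprepared data have been studied numerically, see e.g.~\cite{EVG}. To our knowledge there is no theorem, even for $\eps = 0$, which says what modulation equation governs such data or what pattern they produce.

\medskip

We answer both questions for stationary random initial data with short-range correlations, which need not be Gaussian. The modulation equation is the Hartree equation
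\begin{equation}
\label{eq:hartree}
\partial_t \psi = -(1+\Delta)^2\psi + \big(v - 3\,\E\psi^2\big)\psi .
\end{equation}
The saturated pattern is $\sqrt{v/3}$ times Berry's random wave \cite{Berry}, the Gaussian field whose spectral measure is uniform on the unit sphere. In particular the instability does not saturate at a roll, although rolls are stable. Apart from a small contribution of the initial layer, the relative error at time $t$ is $v t^{3/4}$ up to logarithms. The description therefore persists long after the GL time $1/v$, during a period in which the cubic term balances the linear growth to leading order.

Parts of this picture are familiar in physics. Cahn \cite{Cahn} used Gaussian random waves to describe the linear stage of an isotropic instability. The Hartree closure goes back to Brazovskii \cite{Braz}, and its dynamic version with thermal noise is solved in \cite{MS}; in these works the closure is a formal approximation. The closest rigorous results concern the planar Allen-Cahn equation with white noise data and logarithmically weak coupling. Gabriel, Rosati and Zygouras \cite{GRZ} obtained a limit equation of the form \eqref{eq:hartree} by a tree expansion. Castillo and Dunlap \cite{CD} proved a more general result from the Gaussian Poincar\'e inequality and a comparison principle for the Malliavin derivative; see also \cite{PY}. We share with \cite{CD} the idea of deducing Gaussian behaviour from a bound on this derivative.

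The main work is to obtain such a bound. Equation \eqref{eq:sh} has no comparison principle, and a Gr\"onwall argument costs a factor $\me^{Cvt}$, where $vt$ is a power of the large parameter. Nor is the linearization close to that of \eqref{eq:hartree}, because long-wave modulations of the amplitude are damped at a rate of order $v$. We split off this large part of the linearization as a non-negative operator, and show that the rest is small by a noncommutative Khintchine inequality for Gaussian chaos \cite{HP,BLNV}. Estimates of the same kind are used for dispersive equations in \cite{DNY}. Smallness of the rest yields a Poincar\'e inequality for the law of the solution, and the Poincar\'e inequality in turn yields the smallness.

\medskip

Section \ref{sec:setting} recalls the classical picture and fixes the setting. The main results are stated in Section \ref{sec:results}. Section \ref{sec:approx} analyses the approximation and reduces the problem to a large torus. Section \ref{sec:fields} contains estimates for random fields which satisfy a Poincar\'e inequality. The error bound is proved in Section \ref{sec:proof} and the remaining results in Section \ref{sec:rest}. Section \ref{sec:summary} is a summary. Auxiliary estimates are collected in Appendix \ref{app}.

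\section{The classical picture and the setting}
\label{sec:setting}

We begin with a heuristic calculation, which explains the results but is not used in the proofs. For a superposition $\sum_{j \le J} A_j \me^{ik_j\cdot x} + c.c.$ of $J$ critical plane waves in $\R^2$, the amplitude equations are
\[
\partial_t A_j = \Big(v + 3|A_j|^2 - 6\sum_i |A_i|^2\Big)A_j .
\]
The equilibrium with equal amplitudes has mean square $2Jv/(6J-3)$. For $J=1$ it is a roll, with mean square $2v/3$. For $J \ge 2$ it is unstable, with growth rate $2v/(2J-1)$, and its mean square tends to $v/3$ as $J \to \infty$. At time $t$ the linear flow has confined the spectrum to an annulus of width $t^{-1/2}$, which resolves about $J = t^{1/4}$ directions. One may therefore expect a state of mean square $v/3$ until $vt/J = vt^{3/4}$ is of order one.

We write $L = (1+\Delta)^2$, with symbol $\ell(k) = (1-|k|^2)^2$. Let $0<\delta \ll 1$ and $v(t) = v_0\delta^2 + \eps t$. We consider two cases:
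\begin{itemize}
\item[(S)] \emph{Slow passage:} $\eps = \delta^4$, and $v_0 \in \R$ is fixed. This is the scaling of the central chart in \cite{JHK}.
\item[(Q)] \emph{Fixed parameter:} $\eps = 0$ and $v_0 = 1$.
\end{itemize}
The initial data are
\begin{equation}
\label{eq:data}
u(\cdot,0) = \sigma Z_0, \qquad Z_0 = F(\varphi * \xi), \qquad \delta^N \le \sigma \le 1,
\end{equation}
where $N$ is fixed and $\xi$ is white noise on $\R^d$. The function $\varphi \in C_c^\infty(\R^d)$ is real and radial, with $\widehat\varphi \neq 0$ on the unit sphere. The function $F$ is smooth and odd, $F'>0$, and all derivatives of $F$ are bounded. Thus $F(z) = z$ gives Gaussian data, and $F = \tanh$ gives bounded data. The spectral density $S_0$ of $Z_0$ is smooth, bounded and radial. It is positive on the unit sphere, because the Hermite expansion gives $S_0 \ge (\E F'(\varphi*\xi))^2|\widehat\varphi|^2$. We fix $c_0 \in (0,1/2)$ such that $S_0>0$ for $||k|-1| \le c_0$.

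Let $\varpi(x) = \exp(-\sqrt{1+|x|^2})$. By a solution of \eqref{eq:sh} we mean a weak solution which lies in $L^\infty_tL^2_x \cap L^2_tH^2_x \cap L^4_tL^4_x$ with weight $\varpi$, locally in time. Since $u \mapsto u^3$ is increasing, the weighted energy estimate for two solutions gives
\begin{equation}
\label{eq:weighted}
\int \varpi\, |u - \tilde u|^2(x,t)\,dx \le \me^{Ct}\int \varpi\, |u-\tilde u|^2(x,0)\,dx
\end{equation}
while $v \le 1$. For solutions on a torus of side $\Lambda$ we have
\begin{equation}
\label{eq:energy}
\frac{d}{dt}\int \Big(\tfrac12\big((1+\Delta)u\big)^2 + \tfrac14(u^2-v)^2\Big)dx + \int (\partial_t u)^2dx \le \eps|v|\Lambda^d .
\end{equation}
As $H^2 \subset L^\infty$, smooth periodic data give global smooth solutions. By \eqref{eq:weighted}, periodic approximations of \eqref{eq:data} converge to a unique solution on $\R^d$. Its law is translation invariant, so expressions such as $\E u^2$ do not depend on $x$.

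Throughout we write
\[
\lambda = \log(1/\delta), \qquad \hat v(t) = \delta^2 + \eps t, \qquad \eta(t) = \sigma + (1+t)^{3/4}\hat v(t).
\]
Constants $c$, $C$ and those implied by $\lesssim$ and $\asymp$ may depend on $N, v_0, \varphi, F$. Exponents of $\lambda$ are always absolute, and $X \lessapprox Y$ means $X \lesssim \lambda^{C}Y$. A quantity is \emph{negligible} if it is $O(\delta^j)$ for every $j$. We write $\|X\|_p$ for the $L^p(\PP)$ norm of a random variable with values in a normed space.

\section{Main results}
\label{sec:results}

\subsection{Ansatz and modulation equation}

Equation \eqref{eq:hartree} with initial condition \eqref{eq:data} can be solved explicitly. Put
\[
Z^0(t) = \me^{-tL}Z_0, \qquad n_0(t) = \E Z^0(t)^2, \qquad V(t) = \int_0^t v(s)\,ds .
\]
Then $\psi = y_0^{-1/2}Z^0$, where $y_0' = -2vy_0 + 6n_0$ and $y_0(0) = \sigma^{-2}$. Hence
\begin{equation}
\label{eq:y0}
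y_0(t) = \sigma^{-2}\me^{-2V(t)} + 6\int_0^t \me^{-2(V(t)-V(s))}n_0(s)\,ds, \qquad M(t) := \E\psi(t)^2 = \frac{n_0(t)}{y_0(t)} .
\end{equation}

\begin{remark}
Take $\sigma^2 = \delta$ and introduce the GL variables $\bar t = \delta^2t$, $\bar k = (|k|-1)/\delta$ and $\bar v = v/\delta^2$. By \eqref{eq:y0}, the radial spectral density of $\psi/\delta$ converges to a solution of
\[
\partial_{\bar t}\,\nu = 2\Big(\bar v - 4\bar k^2 - 3\int_\R \nu\, d\bar k\Big)\nu
\]
with constant initial value. This kinetic equation is the $\delta$-independent form of \eqref{eq:hartree}.
\end{remark}

Let $W$ denote Berry's random wave: the centred stationary Gaussian field with covariance $J_0(|x|)$ if $d = 2$, and $\sin|x|/|x|$ if $d = 3$. Convergence in law of fields refers to locally uniform convergence.

\begin{lemma}
\label{lem:approx}
\textup{(Approximation dynamics).} Let $\delta$ be small. For $t \le \delta^{-3}$ the following hold.
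\begin{enumerate}
\item[(i)] $\delta^C \le M(t) \lesssim \hat v(t) + (1+t)^{-1}$ and $(1+t)^{3/4}M(t) \lesssim \eta(t)$.
\item[(ii)] If $t\hat v(t) \ge \lambda^2/4$, then $v(t) \asymp \hat v(t)$ and $M(t) = v(t)/3 + O(1/t)$.
\end{enumerate}
Moreover, the field $\psi(t)/M(t)^{1/2} = Z^0(t)/n_0(t)^{1/2}$ does not depend on $v$ or $\sigma$, and it converges in law to $W$ as $t \to \infty$.
\end{lemma}

\subsection{Error estimates and dynamics}

Our main result quantifies the error of the approximation.

\begin{thm}
\label{thm:error}
\textup{(Validity of the Hartree approximation).} There is an absolute constant $\beta$ with the following property. In case \textup{(S)} or \textup{(Q)}, let $u$ solve \eqref{eq:sh} with initial data \eqref{eq:data}, and let $\delta \le \delta_0(N,v_0,\varphi,F)$. Suppose that $t \ge 0$ satisfies $\eta(t) \le \lambda^{-\beta}$.
\begin{enumerate}
\item[(i)] We have
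\[
\Big\|\sup_{|x| \le 1}|u(x,t) - \psi(x,t)|\Big\|_2 \le \lambda^{\beta-1}\,\eta(t)\,M(t)^{1/2} .
\]
\item[(ii)] Let $F(z) = z$ and $t\hat v(t) \ge \lambda^2$. Then for at least one $s \in \{t/2,t\}$, every linear functional $X$ of $\xi$, and in particular $X = \psi(0,s)$, satisfies
\[
\|u(0,s) - X\|_2 \gtrsim \lambda^{-1/2}\,t^{3/4}v(t)\,M(s)^{1/2} .
\]
\end{enumerate}
\end{thm}

Assertion (ii) shows that the term $t^{3/4}v$ in the relative error is optimal up to logarithms. Combining Assertion (i) with Lemma \ref{lem:approx} identifies the pattern.

\begin{thm}
\label{thm:pattern}
\textup{(Selection of the random wave).} Let $\delta \to 0$ with $\delta^N \le \sigma \le \lambda^{-\beta-1}$, and let $t = t(\delta)$ satisfy
\begin{align*}
\eps^{1/2}|\log\eps| &\le v(t) \le \eps^{3/7}|\log\eps|^{-\beta} && \text{in case \textup{(S)}},\\
v^{-1}|\log v|^2 &\le t \le v^{-4/3}|\log v|^{-2\beta} && \text{in case \textup{(Q)}}.
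\end{align*}
Then $\E u(t)^2/v(t) \to 1/3$, and $\sqrt{3/v(t)}\;u(\cdot,t)$ converges in law to $W$.
\end{thm}

\begin{proof}
In both cases $t\hat v(t) \ge \lambda^2$ and $\eta(t) \le \lambda^{-\beta}$ for small $\delta$. By Theorem \ref{thm:error} and stationarity, the relative error on every unit ball is at most $1/\lambda$. Now apply Lemma \ref{lem:approx}.
\end{proof}

In \cite{JHK} the parameter starts at a fixed distance from the bifurcation, and the onset is then delayed by a time of order $1/\eps$. A simpler argument shows that the eventual jump also lands near the random wave.

\begin{thm}
\label{thm:delay}
\textup{(The jump after a long delay).} Fix $\rho \in (0,1/10]$. Let $v(t) = -\rho + \eps t$ and $u(\cdot,0) = \sigma Z_0$ with $\eps^N \le \sigma \le \eps^{1/4}$. There are times $t_*$ such that, as $\eps \to 0$, we have $v(t_*) \to \rho$ and for every fixed $s \in \R$
\[
M(t_*+s) \to \frac{\rho/3}{1+\me^{-2\rho s}}, \qquad
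\limsup_{\eps\to0}\frac{\E|u-\psi|^2(t_*+s)}{M(t_*+s)} \le C\rho^{1/3}\big(1+\me^{3\rho s}\big).
\]
The constant $C$ does not depend on $\rho$ or $s$.
\end{thm}

For small $\rho$ the error is small up to $s = (10\rho)^{-1}\log(1/\rho)$, when $M$ has already saturated.

\section{Approximation dynamics and reduction to a torus}
\label{sec:approx}

\subsection{Proof of Lemma \ref{lem:approx}}

Since $n_0(t) = (2\pi)^{-d}\int S_0\me^{-2t\ell}dk$, we have
\begin{equation}
\label{eq:n0}
n_0(t) \asymp (1+t)^{-1/2}, \qquad 0 \le -n_0'(t) \lesssim \frac{n_0(t)}{1+t}.
\end{equation}
By \eqref{eq:y0},
\begin{equation}
\label{eq:Minv}
\frac1{M(t)} = \frac{\me^{-2V(t)}}{\sigma^2n_0(t)} + 6\int_0^t \me^{-2(V(t)-V(s))}\frac{n_0(s)}{n_0(t)}\,ds .
\end{equation}
We have $V(t)-V(s) \ge -C$ for $s \le t$, which gives $M \ge \delta^C$. Since $|v| \lesssim \hat v$, the integral is $\gtrsim \min\{t,1/\hat v(t)\}$. For $t \ge \delta^{-2}$ this gives $M \lesssim \hat v$. For $t \le \delta^{-2}$ we have $|V| \lesssim 1$, so
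\[
1/M \gtrsim \sigma^{-2}(1+t)^{1/2} + (1+t) \ge \sigma^{-1}(1+t)^{3/4}.
\]
This proves (i).

If $t\hat v(t) \ge \lambda^2/4$, then $v(t) \asymp \hat v(t)$ and $V(t)-V(s) \ge v(t)(t-s)/3$. The first term of \eqref{eq:Minv} and the contribution of $s \le t/2$ are negligible. For $z = t-s \le t/2$, the integrand differs from $\me^{-2v(t)z}$ by $O\big((\eps z^2 + z/t)\me^{-cv(t)z}\big)$. As $\eps \lesssim v(t)/t$, we obtain $1/M = 3/v + O(1/(tv^2))$, which is (ii).

The spectral measure of $Z^0(t)/n_0(t)^{1/2}$ converges to the uniform probability measure on the unit sphere, and its fourth moment is bounded. So the covariances converge, and the fields are tight by the compact embedding of $H^2_{loc}$ in $C^0_{loc}$. A fixed linear combination of point values has the form $\int p_tZ_0\,dx$, with $\|p_t\|_{L^2} \lesssim 1$ and $\|p_t\|_{L^\infty} \lesssim t^{-1/4}$. The field $Z_0$ has finite range of dependence and all moments. The cumulant of order $j \ge 3$ is therefore $O(\int|p_t|^j) = O(t^{-(j-2)/4})$, and the limit is Gaussian. \qed

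\subsection{Reduction to a torus}
\label{sub:torus}

Let $\Lambda = \delta^{-10}$ and $\mathbb T = (\R/\Lambda\mathbb Z)^d$. We restrict $\xi$ to $[-\Lambda/2,\Lambda/2)^d$ and extend it periodically. This does not change the data for $|x| \le \Lambda/3$. Let $t \le \delta^{-3}$. By \eqref{eq:weighted}, the change of the solution on the ball of radius $2$ is negligible in mean square $L^2$ norm. By \eqref{eq:energy} and stationarity, its mean square $H^2$ norm there is bounded. By interpolation, the change is negligible in the norm of Theorem \ref{thm:error}. The same holds for $Z^0$, and hence for $n_0$, $y_0$ and $\psi$.

Next we discard all Fourier modes of $\xi$ above some threshold. If the threshold is large enough, depending on $\delta$, this causes only negligible changes as well. No constant below depends on the threshold.

From now on all objects, including $n_0$, $y_0$ and $M$, refer to the periodic problem. Thus $\xi$ is a standard Gaussian vector in a finite-dimensional, translation invariant subspace of $L^2(\mathbb T)$. The estimates \eqref{eq:n0} and Lemma \ref{lem:approx}(i),(ii) remain valid. The Sobolev inequality on unit cubes gives
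\begin{equation}
\label{eq:Phi}
\|\Phi\|_p \lesssim (\lambda+p)^{1/2}, \qquad \text{where } \Phi := 1 + \|\varphi*\xi\|_{C^2(\mathbb T)} .
\end{equation}

An unadorned norm $\|\cdot\|$ is the $L^2(\mathbb T)$ norm or the operator norm. Let $e_k = \Lambda^{-d/2}\me^{ik\cdot x}$ for $k \in (2\pi/\Lambda)\mathbb Z^d$. Integrals and convolutions in $k$ are taken with respect to $\Lambda^{-d}\sum_k$. For a stationary field $a$ we put
\[
|a|_k = \|\langle a,e_k\rangle\|_2, \qquad S_a(k) = |a|_k^2, \qquad \text{so that } \E a^2 = \int S_a\,dk .
\]
Functions of $k$ act as Fourier multipliers, and fields act by multiplication. For $\tau \ge 1$ we define
\[
w = \tau^{-1/2}, \qquad R_\tau = (1+\tau\ell)^{-1}, \qquad \Sigma_\tau = \{k : ||k|-1| \le c_0w\}.
\]
We omit the subscript when $\tau$ is fixed. The weight $R$ is concentrated on a shell of width $w$ about the unit sphere. The convolution estimates for $R$ that we need are in Lemma \ref{lem:conv}.

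\section{Regular random fields}
\label{sec:fields}

Let $K>0$ be an even multiplier. We call a real field $a = a(\xi)$ \emph{$(K,p)$-regular} if the following hold. It is odd in $\xi$, commutes with translations, and is a locally Lipschitz $H^2$-valued function with all moments finite. Its derivative with respect to $\xi$ satisfies
\[
\|\mathbf K_a\|_p \le 1, \qquad \text{where } \mathbf K_a(\xi) := \sup_{\|\zeta\| \le 1}\|K^{-1/2}Da(\xi)\zeta\| .
\]
Such a field is centred and stationary. We show that it obeys two estimates which hold for the Gaussian field with spectral density $K$.

\subsection{Wick products}

For centred, jointly stationary fields, not necessarily Gaussian, put
\[
\wick{ab} = ab - \E[ab], \qquad \wick{abc} = abc - a\,\E[bc] - b\,\E[ac] - c\,\E[ab].
\]

\begin{lemma}
\label{lem:wick}
If $a$, $b$, $c$ are $(K_a,8)$-, $(K_b,8)$- and $(K_c,8)$-regular, then $|\wick{abc}|_k^2 \lesssim (K_a*K_b*K_c)(k)$.
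\end{lemma}

\begin{proof}
The variable $X = \langle\wick{abc},e_k\rangle$ is centred because it is odd. Its derivative in the direction $\zeta$ is the sum of $\langle Da\,\zeta,\wick{bc}e_k\rangle$ and two similar terms. For $\|\zeta\| \le 1$ this term is at most
\[
\mathbf K_a\,\|K_a^{1/2}(\wick{bc}e_k)\| = \mathbf K_a\Big(\int K_a(l)\,|\langle\wick{bc},e_{l-k}\rangle|^2\,dl\Big)^{1/2}.
\]
By the Poincar\'e inequality \eqref{eq:pisier} and the inequalities of H\"older and Minkowski,
\[
\|X\|_2^2 \lesssim \int K_a(l)\,\|\langle\wick{bc},e_{l-k}\rangle\|_4^2\,dl + \text{two similar terms}.
\]
The same argument bounds $\|\langle\wick{bc},e_k\rangle\|_4^2$ by $C\int K_b(l)\|\langle c,e_{l-k}\rangle\|_8^2\,dl$ and a similar term. It also gives $\|\langle c,e_k\rangle\|_8^2 \lesssim K_c(k)$. Combining these bounds proves the lemma.
\end{proof}

\subsection{Random multiplication operators}

Fix $16 \le \tau \le \delta^{-3}$. Let $\chi$ be the indicator function of $\{|q| \le w^{1/2}\}$. We split it into $O(\lambda)$ pieces: $\chi_0$ is the indicator of $\{|q| \le w\}$, and $\chi_j$ is the part of $\chi$ on $\{2^{j-1}w < |q| \le 2^jw\}$. Only indices with $2^j \le 2w^{-1/2}$ occur. Define operator-valued bilinear maps by
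\[
\cQ_*(a,b) = R^{1/2}\,(ab - a\chi b - b\chi a)\,R^{1/2}, \qquad
\cQ_{ij}(a,b) = 2^{-|i-j|/2}\,\chi_i\,aRb\,\chi_j .
\]
Here $a\chi b$ is the operator $h \mapsto a\,\chi(bh)$. Since $R^{1/2}$ and $\chi_j$ are bounded from $L^2$ to $L^\infty$, each of these maps satisfies
\begin{equation}
\label{eq:Qcrude}
\|\cQ(a,b)\| \lesssim \|a\|\,\|b\| .
\end{equation}
The map $\cQ_*$ has the form
\begin{equation}
\label{eq:Qmu}
\cQ^\mu(e_{k_1},e_{k_2})\,e_{k_3} = \Lambda^{-d}\mu(k_1,k_2,k_3)\,R(k_3)^{1/2}R(k)^{1/2}\,e_k, \qquad k = k_1+k_2+k_3,
\end{equation}
with $\mu = 1 - \chi(k_2+k_3) - \chi(k_1+k_3)$. For the lower bound in Section \ref{sec:rest} we also need $\cQ_\sharp = \cQ^\mu$, where $\mu$ is the indicator of
\[
\mathcal D = \big\{(k_1,k_2,k_3) \in \Sigma^3 : \ k_1+k_2+k_3 \in \Sigma, \ \ |k_i+k_j| \ge c_1w^{1/2} \text{ for } i \ne j\big\}, \qquad c_1 = c_0^{1/2}/20 .
\]

\begin{lemma}
\label{lem:chaos}
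Let $G$, $G'$ be independent centred stationary Gaussian fields with spectral density $R$. If $\cQ$ is any of $\cQ_*$, $\cQ_{ij}$, $\cQ_\sharp$, then $\|\cQ(G,G')\|_p \lesssim p\lambda^2w^{3/2}$ for all $p \ge 1$.
\end{lemma}

\begin{proof}
The field $G$ is a linear combination of four fields distributed as $\sum_k\gamma_kR(k)^{1/2}e_k$, with independent real standard Gaussians $\gamma_k$. So we may assume that $G$ and $G'$ have this form. By \eqref{eq:nck} it suffices to take $p=1$. Since $\int_{|k|>\varrho}R \lesssim 1/\varrho$, the argument for \eqref{eq:Qcrude} lets us restrict all frequencies to $|k| \le \delta^{-C}$, at a cost $O(\delta^{10})$. By \eqref{eq:nck}, it remains to bound four flattenings of the coefficient tensor by $C\lambda w^{3/2}$. We denote them by their row and column indices, where $k = k_1+k_2+k_3$ on the support:
\[
[k\,|\,k_1k_2k_3], \qquad [kk_1k_2\,|\,k_3], \qquad [kk_1\,|\,k_2k_3], \qquad [kk_2\,|\,k_1k_3].
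\]
The first has orthogonal rows and the second has orthogonal columns. The third is block diagonal in $q = k-k_1 = k_2+k_3$, and the fourth in $q = k-k_2 = k_1+k_3$. All bounds below come from Lemma \ref{lem:conv}.

For $\cQ_*$ the entries are $\Lambda^{-d}\mu\,(R(k)R(k_1)R(k_2)R(k_3))^{1/2}$. The first two flattenings have squared norm $\lesssim \sup R*R*R \lesssim \lambda w^3$. In the third, write $\mu = (1-\chi(q)) - \chi(k_1+k_3)$. The first part gives a block of rank one, with norm
\[
(1-\chi(q))\,(R*R)(q) \lesssim \lambda w^{3/2}.
\]
The second part has row and column sums at most $\sup \chi*R^{1/2} \lesssim \lambda w^{3/2}$, so Schur's test applies. The fourth flattening is symmetric to the third.

For $\cQ_\sharp$ the argument is the same. Each block is dominated entrywise by the matrix of rank one above, and vanishes unless $|q| \ge c_1w^{1/2}$.

For $\cQ_{ij}$ the entries are
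\[
2^{-|i-j|/2}\Lambda^{-d}\,\chi_i(k)\,\chi_j(k_3)\,R(k-k_1)\,R(k_1)^{1/2}R(k_2)^{1/2}.
\]
The first flattening has squared norm at most
\[
2^{-|i-j|}\,\sup\big(\chi_i\,(R*R)\big)\,\sup(\chi_j*R) \lesssim 2^{-|i-j|}\cdot\lambda w2^{-i}\cdot\lambda w^22^{j} \le \lambda^2w^3,
\]
and the second is symmetric. In the other two, each block is dominated entrywise by the matrix
\[
\Lambda^{-d}\chi(k)R(k-q)^{1/2}\,\chi(k_3)R(q-k_3)^{1/2},
\]
which has rank one and norm $(\chi*R)(q) \lesssim \lambda w^{3/2}$.
\end{proof}

Let $\cB_\tau$ be the set of real functions $z$ with $\|R_\tau^{-1/2}z\| \le 1$.

\begin{lemma}
\label{lem:operator}
Let $a$, $b$ be $(R,2p)$-regular, let $\varrho \ge 1$, and let $\cQ$ be as in Lemma \ref{lem:chaos}. Then
\[
\Big\|\sup_{z,z' \in \varrho\cB}\|\cQ(a+z,b+z') - \E\cQ(a,b)\|\Big\|_p \lesssim \varrho^2p\lambda^2w^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $\xi'$ be an independent copy of $\xi$, and take $G$, $G'$ independent of both. Given $\xi$, the field $Da\,\xi'$ is Gaussian with covariance at most $\mathbf K_a^2R$. Thus $\mathbf K_aG$ has the law of $Da\,\xi'$ plus an independent centred Gaussian field. By Jensen's inequality, replacing $Da\,\xi'$ by $\mathbf K_aG$ does not decrease the expectation of any convex function. The same holds for $b$.

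We apply \eqref{eq:pisier} to $\cQ(G,b)$ with $G$ fixed. Since $\E b = 0$, we get
\[
\|\cQ(G,b)\|_{2p} \lesssim \|\mathbf K_b\,\cQ(G,G')\|_{2p} \le \|\cQ(G,G')\|_{2p},
\]
and likewise for $\cQ(a,G')$. Applying \eqref{eq:pisier} to $\cQ(a,b)$ and using H\"older's inequality gives
\[
\|\cQ(a,b) - \E\cQ(a,b)\|_p \lesssim \|\mathbf K_a\cQ(G,b)\|_p + \|\mathbf K_b\cQ(a,G')\|_p \lesssim \|\cQ(G,G')\|_{2p}.
\]
If $z \in \cB$ and $\gamma$ is a standard Gaussian variable, then $\gamma z$ has covariance at most $R$. Hence
\[
\sup_{z\in\cB}\|\cQ(z,b)\| \lesssim \E_G\|\cQ(G,b)\|, \qquad \sup_{z,z'\in\cB}\|\cQ(z,z')\| \lesssim \E\|\cQ(G,G')\|,
\]
and similarly for $\cQ(a,z')$. Expand by bilinearity and apply Lemma \ref{lem:chaos}.
\end{proof}

\section{Proof of Theorem \ref{thm:error}(i)}
\label{sec:proof}

Fix $T$ with $\eta(T) \le \lambda^{-\beta}$. Then $2(1+T) \le \delta^{-3}$. No exponent of $\lambda$ that arises below depends on $\beta$. By choosing $\beta$ large we may therefore assume that $\lambda^C\eta(T) \le 1/\lambda$ for each such exponent $C$.

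We first remove the mean growth rate. Define
\[
m = \E u^2, \qquad r = v-3m, \qquad g(t) = \sigma\exp\int_0^tr, \qquad Z = u/g, \qquad n = \E Z^2, \qquad y = g^{-2}.
\]
All of these except $Z$ are deterministic. Equation \eqref{eq:sh} becomes
\begin{equation}
\label{eq:Z}
\partial_tZ = -LZ - f, \qquad f = g^2\wick{Z^3}, \qquad Z(0) = Z_0 .
\end{equation}
Moreover $y' = -2vy+6n$, so $y$ is given by \eqref{eq:y0} with $n$ in place of $n_0$. The derivative $h = DZ\,\zeta$ solves
\begin{equation}
\label{eq:h}
\partial_th = -Lh - 3g^2\wick{Z^2}h, \qquad h(0) = F'(\varphi*\xi)\,\varphi*\zeta .
\end{equation}
For $\|\zeta\| \le 1$ we have $\|h(0)\| \lesssim 1$ and $\|h(0)\|_{H^2} \lesssim \Phi^2$.

For $T_1 \le T$, let $\cK(\xi,T_1)$ be the least constant such that
\begin{equation}
\label{eq:K}
\|R_{1+t}^{-1/2}h(t)\| \le \cK, \qquad \|h(t)-h(s)\| \le \cK\Big(\frac{t-s}{1+t}\Big)^{1/2}
\end{equation}
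for all $0 \le s \le t \le T_1$ and $\|\zeta\| \le 1$. Put
\[
\cK^*(\xi,T_1) = \max_{\|\zeta\| \le \lambda^2}\cK(\xi+\zeta,T_1).
\]
Both functions are continuous, because $h$ is smooth in $(x,t,\xi)$, and both are non-decreasing in $T_1$. Our bootstrap hypothesis is
\begin{equation}
\label{eq:H}
\tfrac12 \le y/y_0 \le 2 \ \text{ on } [0,T_1], \qquad \PP\big(\cK^*(\xi,T_1) \le 2\lambda^5\big) \ge \tfrac12 .
\end{equation}
It holds for $T_1=0$ by \eqref{eq:Phi}, and it is preserved under increasing limits of $T_1$. We shall show that it implies
\begin{equation}
\label{eq:Hbetter}
|y/y_0-1| \le \tfrac14 \ \text{ on } [0,T_1], \qquad \PP\big(\cK^*(\xi,T_1) \le \lambda^5\big) \ge \tfrac34 .
\end{equation}
By continuity, \eqref{eq:H} then holds for $T_1 = T$. In Steps I--V we assume \eqref{eq:H}, and all times lie in $[0,T_1]$.

\subsubsection*{Step I: A regular modification of $Z$}

By \eqref{eq:H}, \eqref{eq:n0} and Lemma \ref{lem:approx},
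\begin{equation}
\label{eq:g}
\delta^C \le g(t)^2 \lesssim \eta(t)(1+t)^{-1/4}.
\end{equation}
The energy inequality \eqref{eq:energy} gives $|r| \lesssim 1$ and, for every $\xi$, the crude bound
\begin{equation}
\label{eq:crude}
\|Z(t)\|_{H^2} + \frac{\|Z(t)-Z(s)\|}{|t-s|^{1/2}} \le \delta^{-C}\Phi^2 .
\end{equation}
The closed set $\mathcal G = \{\cK^* \le 2\lambda^5\}$ is invariant under translations and under $\xi \mapsto -\xi$. Put
\[
\Theta(\xi) = \min\big\{1,(\lambda^2 - \operatorname{dist}(\xi,\mathcal G))_+\big\}, \qquad \tilde Z = \Theta Z .
\]
By Gaussian isoperimetry \eqref{eq:iso}, $\PP(\Theta<1) \le \me^{-\lambda^4/4}$. By \eqref{eq:Phi} and H\"older's inequality, $\delta^{-C}\Phi^6\mathbf 1_{\Theta<1}$ is negligible in $L^p(\PP)$ for $p \le \lambda^2$. Hence replacing $Z$ by $\tilde Z$ causes only negligible errors in the expectations below, uniformly in $k$.

We have $D\tilde Z = \Theta\,DZ + Z\,D\Theta$. Here $\cK \le 2\lambda^5$ where $\Theta>0$, and $\|D\Theta\| \le \mathbf 1_{\Theta<1}$ almost everywhere. For $t/2 \le s \le t$, put $\vartheta = (1+t-s)/(1+t)$. By \eqref{eq:K}, the difference $z = h(t)-h(s)$ satisfies
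\[
\|z\|^2 + (1+t-s)\langle z,Lz\rangle \lesssim \cK^2\vartheta .
\]
It follows that
\begin{equation}
\label{eq:regular}
\tilde Z(t) \text{ is } (C\lambda^{10}R_{1+t},\lambda^2)\text{-regular}, \qquad
\tilde Z(t)-\tilde Z(s) \text{ is } (C\lambda^{10}\vartheta R_{1+t-s},\lambda^2)\text{-regular}.
\end{equation}

\subsubsection*{Step II: Estimate the spectral density}

\begin{lemma}
\label{lem:spectral}
We have
\begin{equation}
\label{eq:close}
|Z(t)-Z^0(t)|_k \lessapprox \eta(t)R_{1+t}(k), \qquad |n/n_0-1| + |y/y_0-1| \lessapprox \eta(t), \qquad |r(t)| \lesssim \frac{\lambda^2}{1+t}.
\end{equation}
For $t \ge 1$ we also have
\begin{equation}
\label{eq:Zt}
|Z(t)|_k \lesssim R_t(k), \qquad |\partial_tZ(t)|_k^2 \lesssim t^{-2}\big(R_t(k)^{1/2} + t^{-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:wick} and Lemma \ref{lem:conv}(d) to the fields in \eqref{eq:regular}. The Wick product is trilinear, so for $t/2 \le s \le t$
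\begin{equation}
\label{eq:cubic}
|\wick{Z(t)^3}|_k \lessapprox (1+t)^{-3/4}, \qquad
|\wick{Z(t)^3} - \wick{Z(s)^3}|_k \lessapprox \vartheta^{1/4}(1+t)^{-3/4}.
\end{equation}
With \eqref{eq:g} this gives $|f(t)|_k \lessapprox \eta(t)/(1+t)$. By Duhamel's formula and the monotonicity of $\eta$,
\[
|Z(t)-Z^0(t)|_k \lessapprox \eta(t)\int_0^t\frac{\me^{-(t-s)\ell(k)}}{1+s}\,ds \lessapprox \eta(t)R_{1+t}(k).
\]
Since $\int R_{1+t}^2 \lesssim n_0(t)$, the bound for $n/n_0$ follows. The bound for $y/y_0$ follows because all terms in \eqref{eq:y0} are positive. In particular $m \asymp M$, and the first part of \eqref{eq:Hbetter} holds.

For $t \ge 1$ we have $|Z^0|_k \lesssim R_t$, and hence $|Z|_k \lesssim R_t$. Therefore
\[
|n'| \le 2\int\big(\ell|Z|_k^2 + |Z|_k|f|_k\big)dk \lesssim n/t .
\]
If $t\hat v(t) \le \lambda^2$, the bound for $r$ follows from Lemma \ref{lem:approx}(i). Otherwise $m \asymp \hat v(t)$ on $[t/2,t]$, by Lemma \ref{lem:approx}(ii). From $m = g^2n$ we obtain $r' = -6mr + \eps - 3mn'/n$. Integrating over $[t/2,t]$ gives
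\[
|r(t)| \lesssim \hat v\,\me^{-ct\hat v} + \eps/\hat v + 1/t \lesssim 1/t .
\]

The bound for $r$ controls the increments of $g^2$. Together with \eqref{eq:cubic} it gives
\[
|f(t-z)-f(t)|_k \lessapprox \frac{\eta(t)}{t}\Big(\frac{1+z}{t}\Big)^{1/4}, \qquad t \ge 1, \quad 0 \le z \le t/2 .
\]
Duhamel's formula on $[t/2,t]$ yields
\[
\partial_tZ(t) = -L\me^{-tL/2}Z(t/2) - \me^{-tL/2}f(t) + \int_0^{t/2}L\me^{-zL}\big(f(t-z)-f(t)\big)dz .
\]
In the norm $|\cdot|_k$, the first two terms are $O(R_t/t)$. The integral is $O\big(t^{-1}(R_t^{1/4}+t^{-1/4})\big)$. This proves \eqref{eq:Zt}.
\end{proof}

\subsubsection*{Step III: Estimate the random operators}

For dyadic $\tau$ with $16 \le \tau \le 2T_1$, let $I_\tau = [\tau/4,\tau]\cap[0,T_1]$. On $I_\tau$ we have $R_{1+t} \asymp R_\tau$.

\begin{lemma}
\label{lem:event}
There is $P = \lambda^C \ge \lambda^2$ such that the following holds with probability at least $3/4$. We have $\Phi \le \lambda^2$, and
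\begin{equation}
\label{eq:good}
\big\|\cQ(Z(s)+z,Z(t)+z') - \E\cQ(Z(s),Z(t))\big\| \le Pw^{3/2}
\end{equation}
for all such $\tau$, all $s,t \in I_\tau$, all $z,z' \in \lambda^8\cB_\tau$, and all $\cQ \in \{\cQ_*,\cQ_{ij}\}$.
\end{lemma}

\begin{proof}
Fix $\tau$, $s$, $t$ and $\cQ$. Apply Lemma \ref{lem:operator} with $p = \lambda^2/2$ to $\tilde Z(s)/(C\lambda^5)$ and $\tilde Z(t)/(C\lambda^5)$. By Markov's inequality, the bound \eqref{eq:good} holds for $\tilde Z$, with $P/2$ in place of $P$, outside an event of probability $\me^{-\lambda^2/2}$. This probability is negligible. We may therefore take a union over all $\tau$ and $\cQ$, and over $s$, $t$ in a grid of mesh $\delta^{C'}$, for any fixed $C'$. We also exclude the events $\Theta<1$ and $\Phi>\lambda^2$, whose probabilities tend to zero. If $C'$ is large, \eqref{eq:Qcrude} and \eqref{eq:crude} extend the bound from the grid to all times.
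\end{proof}

\subsubsection*{Step IV: Estimate the linearized flow}

This step is deterministic.

\begin{proposition}
\label{prop:flow}
Let $\xi$ be a point at which $\Phi \lesssim \lambda^2$ and at which the bounds \eqref{eq:good} hold with $z = z' = 0$. Then $\cK(\xi,T_1) \le \lambda^5$.
\end{proposition}

\begin{proof}
Let $\|\zeta\| \le 1$. Since $\sigma\lambda^2$ is small, local existence theory in $L^\infty$ gives $|u| \le 1$ for $t \le 8$. On this interval \eqref{eq:h} has a bounded potential, so
\[
\|h(t)\| \lesssim 1, \qquad \|h(t)\|_{H^2} + \|\partial_th\|_{L^2_tL^2_x} \lesssim \lambda^4 .
\]
This gives \eqref{eq:K} for $t \le 8$.

\emph{Splitting of the potential.} On $I_\tau$ we measure time in units of $\tau$, and denote the time derivative by a prime. Equation \eqref{eq:h} reads
\begin{equation}
\label{eq:split}
h' = -(\tau L + B^*B + Q)h, \qquad B = (6\tau)^{1/2}g\,\chi Z, \qquad Q = 3\tau g^2\big(\wick{Z^2} - 2Z\chi Z\big),
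\end{equation}
where $\chi Z$ is the operator $h \mapsto \chi(Zh)$. The operator $B^*B$ can be large, but it is non-negative. The mean of $Z\chi Z$ is the multiplier $S_Z*\chi$, which is $O(\lambda w^{3/2})$ by \eqref{eq:Zt} and Lemma \ref{lem:conv}(a). So \eqref{eq:good} for $\cQ_*$ and \eqref{eq:g} give
\begin{equation}
\label{eq:Qsmall}
\|R^{1/2}QR^{1/2}\| \lesssim \tau^{1/4}g^2P \lesssim \eta(T)P .
\end{equation}
Since $R^{-1} = 1+\tau L$, it follows that $(\|h\|^2)' \le C\eta(T)P\|h\|^2$. There are $O(\lambda)$ intervals $I_\tau$, so
\begin{equation}
\label{eq:hL2}
\|h(t)\| \lesssim 1 \quad\text{on } [0,T_1].
\end{equation}

We still need a smoothing estimate which is uniform in the size of $B$. Let $J$ be a subinterval of $I_\tau$ of rescaled length $\theta = \lambda^{-7}$. By \eqref{eq:close} we have $|g'/g| \lesssim \lambda^2$, so $g$ varies by a bounded factor on $J$. Let $\gamma \lesssim \eta(T)$ be the value of $\tau^{1/4}g^2$ at some point of $J$, and put
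\[
\Pi_j = \gamma w^{-1/2}2^{-j}, \qquad \Pi = \sum_j\Pi_j\chi_j .
\]

\emph{Coercivity of $B$.} The mean of $BRB^*$ is the multiplier $6\tau g^2\chi\,(S_Z*R)$. By \eqref{eq:close} we have $S_Z \ge c$ on $\Sigma$. So this mean is at least $c\Pi$, by Lemma \ref{lem:conv}(c). For $i \le j$ we have $\gamma2^{j-i} \le 2\Pi_i$. Hence \eqref{eq:good} for $\cQ_{ij}$ gives, for all $i$ and $j$,
\[
\|\chi_i(BRB^* - \E BRB^*)\chi_j\| \lesssim \gamma P2^{|i-j|/2} \lesssim \gamma^{1/2}P\,(1+\Pi_i)^{1/2}(1+\Pi_j)^{1/2}.
\]
There are $O(\lambda)$ indices, and $\lambda\gamma^{1/2}P$ is small. Therefore
\begin{equation}
\label{eq:coercive}
1+\Pi \lesssim 1+BRB^* \quad\text{on } J.
\end{equation}

\emph{Time regularity of $B$.} Let $s,t \in J$ in rescaled time, and let $a = Z(t)-Z(s)$. By \eqref{eq:Zt} and Lemma \ref{lem:conv}, on the support of $\chi_j$ we have
\[
S_a*R \lesssim \lambda|t-s|^2w2^{-j}, \qquad S_Z*R \lesssim \lambda w2^{-j}.
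\]
By \eqref{eq:good} for $\cQ_{jj}$, the operators $\chi_jaRa\chi_j$ and $\chi_jZRZ\chi_j$ differ from their means by at most $4Pw^{3/2}$. Using $|g'/g| \lesssim \lambda^2$ as well, we obtain
\begin{equation}
\label{eq:Bincr}
\|\chi_j(B(t)-B(s))R^{1/2}\|^2 \lesssim \lambda^5\Pi_j|t-s|^2 + \gamma P .
\end{equation}
Let $\bar B_j$ be the piecewise linear interpolant of $\chi_jB$ on a uniform partition of $J$, with mesh comparable to $\min\{\theta,(\gamma P/\Pi_j)^{1/2}\}$. Since $\gamma P \le \theta^2$, \eqref{eq:Bincr} gives
\[
\|(\chi_jB - \bar B_j)R^{1/2}\|^2 \lesssim \lambda^5\gamma P, \qquad \|\bar B_j'R^{1/2}\|^2 \lesssim \lambda^5(1+\Pi_j).
\]
Put $\bar B = \sum_j\bar B_j$. The summands have orthogonal ranges, so
\begin{equation}
\label{eq:Bbar}
\|(B-\bar B)R^{1/2}\|^2 \lesssim \lambda^6\gamma P, \qquad \bar B'R\bar B'^* \lesssim \lambda^6(1+\Pi).
\end{equation}
By the first bound, \eqref{eq:coercive} also holds for $\bar B$. For small $\delta$ the second bound then gives
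\[
\bar B'R\bar B'^* \le \theta^{-1}(1+\bar BR\bar B^*).
\]

\emph{Smoothing.} We apply Lemma \ref{lem:smoothing} on $J$ to $\me^{-t}h(t)$, with
\[
\cL = 1+\tau L, \qquad \cN = B^*B - \bar B^*\bar B + Q .
\]
With $\cA = \cL+\bar B^*\bar B$ we have $\|\bar B\cA^{-1/2}\| \le 1$ and $\|\cL^{1/2}\cA^{-1/2}\| \le 1$. So \eqref{eq:Qsmall} and \eqref{eq:Bbar} give $\|\cA^{-1/2}\cN\cA^{-1/2}\| \lesssim \lambda^3(\gamma P)^{1/2}$. By \eqref{eq:crude} we have $\|\cN\| \le \delta^{-C}$. The lemma applies because $\lambda^4(\gamma P)^{1/2}$ is small.

Every time $t \in [8,T_1]$ is the right endpoint of such an interval $J$, with $\tau/2 \le t \le \tau$. The lemma and \eqref{eq:hL2} give \eqref{eq:K} with constant $C\theta^{-1/2} = C\lambda^{7/2}$ when $s$ lies in the second half of $J$. For earlier $s$, the second bound in \eqref{eq:K} follows from \eqref{eq:hL2} with the same constant.
\end{proof}

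\subsubsection*{Step V: Close the bootstrap}

Let $\xi$ lie in the event of Lemma \ref{lem:event}, and let $\|\zeta\| \le \lambda^2$. On the segment $\xi_\alpha = \xi+\alpha\zeta$, $0 \le \alpha \le 1$, we have $\Phi \lesssim \lambda^2$. Proposition \ref{prop:flow} gives $\cK(\xi_0,T_1) \le \lambda^5$. Suppose that $\cK \le 2\lambda^5$ on the segment up to $\xi_\alpha$. Integrating the derivative along the segment gives
\[
Z(t;\xi_\alpha) - Z(t;\xi) \in C\lambda^7\cB_\tau \subset \lambda^8\cB_\tau, \qquad t \in I_\tau .
\]
By \eqref{eq:good}, Proposition \ref{prop:flow} applies at $\xi_\alpha$, so $\cK(\xi_\alpha,T_1) \le \lambda^5$. By continuity this holds on the whole segment. Thus $\cK^*(\xi,T_1) \le \lambda^5$, and \eqref{eq:Hbetter} is proved.

Lemma \ref{lem:spectral} now holds on $[0,T]$. We write
\[
u-\psi = g\,(Z-Z^0) + \big(g - y_0^{-1/2}\big)Z^0 .
\]
For a stationary field, the Sobolev inequality gives $\E\sup_{|x|\le1}a^2 \lesssim \int(1+|k|^4)S_a\,dk$. For $a = Z^0$ this is $O(n_0)$. For $a = Z-Z^0$ it is $\lessapprox \eta^2n_0$, by \eqref{eq:close} and Lemma \ref{lem:conv}(a). Since $n_0/y_0 = M$, Assertion (i) follows. \qed

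\section{Proofs of Theorem \ref{thm:error}(ii) and Theorem \ref{thm:delay}}
\label{sec:rest}

\subsection{The lower bound}

We test the solution against an explicit element of the third Wiener chaos. Take $T = \tau = t$, so that $w = t^{-1/2}$.

First we show that $\mathcal D$ has measure $\gtrsim w^4$. For $d=2$, use complex notation and take
\[
k_1 = \varrho_1\me^{i(\phi+\alpha_1)}, \qquad k_2 = \varrho_2\me^{i(\phi+\alpha_2)}, \qquad k_3 = -\varrho_3\me^{i\phi},
\]
with $\phi$ arbitrary, $|\varrho_j-1| \le c_0w/4$ and $2c_1w^{1/2} \le \alpha_j \le 4c_1w^{1/2}$. These triples lie in $\mathcal D$, because $\me^{i\alpha_1}+\me^{i\alpha_2}-1$ is within $\alpha_1\alpha_2$ of $\me^{i(\alpha_1+\alpha_2)}$. For $d=3$, the pairs $k_1,k_2 \in \Sigma$ with $1 \le |k_1+k_2| \le 3/2$ have measure $\gtrsim w^2$. For each pair, $\Sigma\cap(\Sigma-k_1-k_2)$ contains a tube of radius $cw$ about a circle of radius $\asymp 1$. The remaining conditions on $k_3$ remove only two balls of radius $c_1w^{1/2}$, which leaves measure $\gtrsim w^2$.

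For $t/2 \le s \le t$ define
\[
\Xi_s = w^{-3/2}\Lambda^{-d}\,\me^{-(t-s)L}\sum_{(k_1,k_2,k_3)\in\mathcal D}\langle Z_0,e_{k_1}\rangle\langle Z_0,e_{k_2}\rangle\langle Z_0,e_{k_3}\rangle\,e_{k_1+k_2+k_3}.
\]
This field is real and stationary. No two of the $k_j$ sum to zero, so it lies in the third Wiener chaos and is orthogonal to all linear functionals of $\xi$. On $\Sigma$ we have $S_0 \asymp 1$, $R \asymp 1$ and $t\ell \lesssim 1$. Wick's formula and Lemma \ref{lem:conv}(d) give
\begin{equation}
\label{eq:Xi}
\E\,\Xi_s^2 \lesssim \lambda w, \qquad \E\big[\Xi_s\wick{Z^0(s)^3}\big] \gtrsim w^{-3/2}w^4 = w^{5/2}.
\end{equation}

Let $a_0$ be the Fourier restriction of $Z_0$ to $\Sigma$. It is $(CR,16)$-regular, and $\E\cQ_\sharp(a_0,a_0) = 0$. By the symmetry of $\mathcal D$, the operator norm of $R^{-1/2}D\Xi_s$ is at most $Cw^{-3/2}\|\cQ_\sharp(a_0,a_0)\|$. So Lemma \ref{lem:operator} shows that $\Xi_s$ is $(C\lambda^4R,8)$-regular.

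The difference $\wick{Z^3} - \wick{(Z^0)^3}$ is a sum of three terms $\wick{(Z-Z^0)ab}$ with $a,b \in \{Z,Z^0\}$. The expectation of a field times the Wick product of three others is their joint cumulant, which is symmetric in all four. Lemma \ref{lem:wick}, \eqref{eq:regular} and \eqref{eq:close} therefore give
\[
\big|\E\big[\Xi_s\wick{(Z-Z^0)ab}\big]\big| = \big|\E\big[(Z-Z^0)\wick{\Xi_s\,ab}\big]\big| \le \int|Z-Z^0|_k\,|\wick{\Xi_s\,ab}|_k\,dk \lessapprox \eta(t)w^{5/2}.
\]
Hence the second bound in \eqref{eq:Xi} also holds with $Z$ in place of $Z^0$.

On $[t/2,t]$ we have $g^2 \asymp v(t)/w$. By \eqref{eq:Z},
\[
\E[\Xi_{t/2}Z(t/2)] - \E[\Xi_tZ(t)] = \int_{t/2}^tg^2\,\E\big[\Xi_s\wick{Z(s)^3}\big]ds \gtrsim tv(t)w^{3/2}.
\]
So $|\E[\Xi_sZ(s)]| \gtrsim tv(t)w^{3/2}$ for $s=t/2$ or for $s=t$. Now $g \asymp (M/w)^{1/2}$, which gives
\[
|\E[\Xi_s(0)u(0,s)]| \gtrsim tv(t)\,w\,M(s)^{1/2}.
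\]
By Section \ref{sub:torus}, this also holds for the solution on $\R^d$. Subtracting a linear functional $X$ from $u(0,s)$ does not change the left side. The Cauchy-Schwarz inequality and \eqref{eq:Xi} now prove Assertion (ii). \qed

\subsection{Proof of Theorem \ref{thm:delay}}

Put $I(t) = 6\sigma^2\int_0^t\me^{2V}n_0\,ds$. By \eqref{eq:y0} we have $6M = I'/(1+I)$. Define $t_*$ by $I(t_*) = 1$. Here $V(t) = -t(\rho-\eps t/2)$. So for every small $c>0$, we have $I \to 0$ at time $(2\rho-c)/\eps$ and $I \to \infty$ at time $(2\rho+c)/\eps$. Thus $v(t_*) \to \rho$. For $t \ge 3\rho/(2\eps)$ we have $I''/I' = 2v+o(1) \ge \rho/2$. It follows that $I'(t_*+s) \to 2\rho\me^{2\rho s}$ and $I(t_*+s) \to \me^{2\rho s}$, which gives the limit of $M$. From $M' \le 2vM-6M^2$ we also get $M \le \rho$ for $t \le 3\rho/\eps$, when $\eps$ is small.

We estimate $z = u-\psi$ on a torus, with constants independent of its size, and let the size tend to infinity with $\eps$ fixed. We have
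\[
\partial_tz = -Lz + vz - (u^3-\psi^3) - \wick{\psi^3}, \qquad (u^3-\psi^3)z \ge 0 .
\]
Hence $\E z(1)^2 \lesssim \sigma^6$. By Young's inequality,
\[
\tfrac12(\E z^2)' \le (v+M)\,\E z^2 + \frac14\int\frac{|\wick{\psi^3}|_k^2}{\ell(k)+M}\,dk .
\]
For $t \ge 1$ the field $\psi$ is $(CMt^{1/2}R_t,8)$-regular. By Lemma \ref{lem:wick} and Lemma \ref{lem:conv}(e), the integral is $\lesssim M^{5/2}\log(2/M) \lesssim M^{7/3}$. Since $y_0' = (6M-2v)y_0$, we obtain
\[
(y_0\E z^2)' \le 8M\,y_0\E z^2 + Cn_0M^{4/3},
\]
and therefore
\[
\frac{\E z(t)^2}{M(t)} \lesssim \frac{(1+I(t))^{4/3}}{n_0(t)}\Big(\sigma^4 + \int_1^tn_0M^{4/3}\,dt'\Big).
\]
Take $t = t_*+s$. For $t' \le \rho/\eps$ we have $M(t') \lesssim \sigma^2\me^{-\rho t'}$. This range and the term $\sigma^4$ contribute $O(\eps^{-1/2}\sigma^{8/3}) = o(1)$ for fixed $\rho$ and $s$. For $\rho/\eps \le t' \le t$ we have $n_0(t') \lesssim n_0(t)$, and $\int M^{4/3}dt' \le \rho^{1/3}\log(1+I(t))$. The total is at most $C\rho^{1/3}(1+I(t))^{3/2} + o(1)$, as claimed. \qed

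\section{Summary}
\label{sec:summary}

For random initial data in two and three dimensions, the Hartree equation \eqref{eq:hartree} plays the role that the GL equation plays on the line. It describes the growth and the saturation of the instability, both in slow passage and at fixed parameter, and it remains accurate far beyond the GL time scale. The pattern it selects is Berry's random wave, whatever the functions $\varphi$ and $F$ that define the data.

The description reaches the scale $vt^{3/4} \sim 1$ up to logarithms. By Theorem \ref{thm:error}(ii), at the end of this range the part of the solution which is nonlinear in Gaussian data is no longer small by any power of $\delta$. We have not proved what happens afterwards. The calculation in Section \ref{sec:setting} suggests that in the plane this is the scale on which roll domains begin to form. We have also used the symmetry $u \mapsto -u$. A quadratic term would introduce resonant triads, and we expect it to change the scaling.

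\appendix

\section{Technical estimates}
\label{app}

\subsubsection*{Gaussian inequalities}

We use three known results. Let $\xi$, $\xi'$ be independent standard Gaussian vectors in $\R^n$, $n \ge 2$.

Pisier's inequality \cite{Pisier} concerns a locally Lipschitz, almost everywhere differentiable, integrable function $X$ with values in a Banach space. For $p \ge 1$ it states that
\begin{equation}
\label{eq:pisier}
\|X(\xi)-\E X\|_p \le \tfrac\pi2\,\|DX(\xi)\xi'\|_p .
\end{equation}
For scalar $X$ the right side is at most $C\sqrt p\,\|\nabla X\|_p$, which is the Poincar\'e inequality.

The Gaussian isoperimetric inequality \cite[Ch.~1]{LT} implies that, for closed $\mathcal G$ and $\varrho \ge 0$,
\begin{equation}
\label{eq:iso}
\PP(\xi\in\mathcal G) \ge \tfrac12 \quad\Longrightarrow\quad \PP\big(\operatorname{dist}(\xi,\mathcal G) > \varrho\big) \le \me^{-\varrho^2/2}.
\end{equation}

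Finally, let $X = \sum_{i,j}\xi_i\xi_j'A_{ij}$, where the $A_{ij}$ are matrices of size at most $n$. Their four \emph{flattenings} are the block row and the block column formed from all the $A_{ij}$, and the two block matrices $(A_{ij})_{i,j}$ and $(A_{ij})_{j,i}$. Let $\mathfrak s$ be the largest of their operator norms. Then
\begin{equation}
\label{eq:nck}
\E\|X\| \le C\,\mathfrak s\log n, \qquad \|X\|_p \le Cp\,\E\|X\| .
\end{equation}
The first bound is the iterated noncommutative Khintchine inequality; see \cite{HP} and \cite[Sec.~2.3]{BLNV}. It extends to complex matrices by taking real and imaginary parts. The second bound holds for Gaussian chaos of order two in any Banach space \cite[Ch.~3]{LT}.

\subsubsection*{Convolution estimates}

\begin{lemma}
\label{lem:conv}
Let $1 \le \tau,\tau_i \le \delta^{-3}$, $w = \tau^{-1/2}$ and $w_i = \tau_i^{-1/2}$. In \textup{(b)} and \textup{(c)} assume $\tau \ge 16$.
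\begin{enumerate}
\item[(a)] $\int R \asymp w$ and $\int(1+|k|^4)R^2 \lesssim w$. The integral of $R^{1/2}$ over any ball of radius $\varrho \in [w,1]$ is $O(\lambda w\varrho)$.
\item[(b)] $(R^{1/2}*R)(q) \lesssim \lambda w^2/(w+|q|)$ for $|q| \le 1/2$, and $(R*R)(q) \lesssim \lambda w^{3/2}$ for $|q| \ge c_1w^{1/2}$.
\item[(c)] $(\mathbf 1_\Sigma*R)(q) \gtrsim w^2/(w+|q|)$ for $|q| \le w^{1/2}$.
\item[(d)] $R_{\tau_1}*R_{\tau_2}*R_{\tau_3} \lesssim \lambda w_1w_2w_3$.
\item[(e)] $\int(R*R*R)\,R_{\tau_1}\,dk \lesssim w^3w_1\log(2/w_1)$. This holds for all $\tau,\tau_1 \ge 1$ on any torus with $\Lambda \ge \max\{\tau,\tau_1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\nabla\log R| \lesssim 1/w$, the lattice sums are comparable to the corresponding integrals over $\R^d$, and we estimate the latter. Part (a) follows in polar coordinates, because a sphere meets a ball of radius $\varrho$ in area $O(\varrho^{d-1})$.

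(b) For $|q| \le w$ use (a). Otherwise write $k = \varrho\omega$ with $|\omega| = 1$, and let $\omega_1$ be the component of $\omega$ along $q$. Then
\[
R(k-q) = \frac{w^2}{w^2 + 4\varrho^2|q|^2(\omega_1-\omega_*)^2}, \qquad \omega_* = \frac{\varrho^2-1+|q|^2}{2\varrho|q|},
\]
and the distribution of $\omega_1$ on the sphere has density $\lesssim (1-\omega_1^2)^{-1/2}$. Let $|q| \le 1/2$. If $|\varrho-1| \le |q|/4$, then $|\omega_*| \le 3/5$, so the spherical mean of $R(k-q)$ is $O(w/|q|)$. The integral of $R^{1/2}$ over these $\varrho$ is $O(\lambda w)$. For all other $k$ we have $R(k)^{1/2} \lesssim w/|q|$, and we use $\int R \lesssim w$. This proves the first bound, and also the second for $|q| \le 1/2$. Let $|q| \ge 1/2$. If $|\varrho-1| \le 1/2$, the spherical mean is $O(w^{1/2})$. Otherwise $R(k) \lesssim w^2$. This proves the second bound.

(c) If $k = \varrho\omega \in \Sigma$, $|q|^2 \le w$ and $|q\cdot\omega| \le w$, then $R(k-q) \gtrsim 1$. These $k$ have measure $\gtrsim w\min\{1,w/|q|\}$.

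(d), (e) We have $R = w\operatorname{Im}(|k|^2-1-iw)^{-1}$. Let $z = \sqrt{1+iw}$. The inverse Fourier transform $\check R$ is $w$ times the imaginary part of $\frac i4H_0^{(1)}(z|x|)$ if $d=2$, and of $\me^{iz|x|}/(4\pi|x|)$ if $d=3$. Hence
\[
|\check R(x)| \lesssim w\,(1+|x|)^{-(d-1)/2}\me^{-cw|x|}.
\]
Moreover
\[
\int(1+|x|)^{-2(d-1)}\me^{-cw_1|x|}dx \lesssim \log(2/w_1).
\]
Part (e) follows by Plancherel's theorem. For $|k| \ge 1/2$, the mean of $\me^{ik\cdot x}$ over the sphere of radius $|x|$ is $O((1+|x|)^{-(d-1)/2})$. As the kernels are radial, the same integral proves (d) for such $k$.

For $|k| \le 1/2$, write the convolution as $\int R_{\tau_3}(k-q)(R_{\tau_1}*R_{\tau_2})(q)\,dq$. The region $||k-q|-1| \ge 1/4$ contributes $O(w_3^2w_1w_2)$. In the remaining region $1/4 \le |q| \le 7/4$, and it suffices to show that $\int R_{\tau_1}(l)R_{\tau_2}(l-q)\,dl \lesssim w_1w_2$. Where $|l|$ and $|l-q|$ are both within $1/16$ of $1$, their gradients are uniformly linearly independent, so they can be used as coordinates. Elsewhere one factor is $O(w_i^2)$, and we integrate the other.
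\end{proof}

\subsubsection*{A smoothing estimate}

The constants in the following lemma do not depend on the size of $\bar B$.

\begin{lemma}
\label{lem:smoothing}
Let $\cL \ge 1$ be self-adjoint on a Hilbert space, $R = \cL^{-1}$ and $0<\theta \le 1$. Let $\bar B(t)$, $0 \le t \le \theta$, be a continuous, piecewise $C^1$ family of bounded operators with
\[
\bar B'R\bar B'^* \le \theta^{-1}(1+\bar BR\bar B^*).
\]
Put $\cA = \cL+\bar B^*\bar B$. Let $\cN(t)$ be a continuous family of bounded operators with $\|\cA^{-1/2}\cN\cA^{-1/2}\| \le \kappa$ and $\|\cN\| \le \Gamma$, where $\Gamma \ge 2$. There is an absolute constant $c>0$ such that the following holds if $\kappa\log\Gamma \le c$. Every solution of $h' = -(\cA+\cN)h$ with $h(0)$ in the domain of $\cL$ satisfies
\[
\|\cL^{1/2}h(t)\| \lesssim \theta^{-1/2}\|h(0)\|, \qquad \|h(t)-h(s)\| \lesssim \Big(\frac{t-s}{\theta}\Big)^{1/2}\|h(0)\|, \qquad \frac\theta2 \le s \le t \le \theta,
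\]
with absolute constants.
\end{lemma}

\begin{proof}
First let $\cN = 0$, and put $E = \langle h,\cA h\rangle$. Then
\[
E' = -2\|\cA h\|^2 + 2\operatorname{Re}\langle\bar Bh,\bar B'h\rangle .
\]
We have $\|R^{1/2}\bar B^*\bar Bh\| = \|R^{1/2}(\cA-\cL)h\| \le \|\cA h\|+E^{1/2}$. The hypothesis on $\bar B'$ gives
\[
|\langle\bar Bh,\bar B'h\rangle| \le \|R^{1/2}\bar B'^*\bar Bh\|\,E^{1/2} \le \theta^{-1/2}\big(\|\cA h\|+2E^{1/2}\big)E^{1/2}.
\]
Hence $E'+\|h'\|^2 \le 5E/\theta$. Moreover $\int_s^tE \le \|h(s)\|^2/2$. So the evolution operator $U(t,s)$ satisfies
\begin{equation}
\label{eq:U}
\|\cA(t)^{1/2}U(t,s)\| \lesssim (t-s)^{-1/2}, \qquad \|(U(t,s)-1)\cA(s)^{-1/2}\| \lesssim (t-s)^{1/2}.
\end{equation}
The adjoint of $U$ is the evolution operator of the time-reversed family, which satisfies the same hypothesis. Therefore $\|U(t,s)\cA(s)^{1/2}\| \lesssim (t-s)^{-1/2}$. Splitting the interval at its midpoint gives
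\[
\|\cA(t)^{1/2}U(t,s)\cA(s)^{1/2}\| \lesssim (t-s)^{-1}.
\]

For general $\cN$, put $a(t) = \|\cA(t)^{1/2}h(t)\|$, which is bounded on $[0,\theta]$. By Duhamel's formula,
\[
a(t) \lesssim t^{-1/2}\|h(0)\| + \int_0^t\min\Big\{\frac{\kappa}{t-s},\frac{\Gamma}{(t-s)^{1/2}}\Big\}\,a(s)\,ds .
\]
Let $a_* = \sup_tt^{1/2}a(t)$. The part $s \le t/2$ of the integral is $O(\kappa a_*t^{-1/2})$. We split the rest at $t-s = (c/\Gamma)^2$, and find that it is $O\big((c+\kappa\log(\Gamma/c))a_*t^{-1/2}\big)$. For small $c$ both parts can be absorbed, so $a_* \lesssim \|h(0)\|$. This is the first estimate. The second follows from the first, the bounds on $U$, and the formula
\[
h(t)-h(s) = (U(t,s)-1)h(s) - \int_s^tU(t,t')\cN(t')h(t')\,dt' . \qedhere
\]
\end{proof}

\end{document}
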